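\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Lattice animals are not mean-field below eight dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox{13cm}{\textbf{Abstract.} Let $a_n$ be the number of site animals (polycubes) or of bond animals of size $n$ in $\Z^d$, counted up to translation, and let $\lambda$ be its growth rate. Mean-field theory gives $a_n\asymp n^{-5/2}\lambda^n$. We prove that
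\[
\limsup_{n\to\infty}\, n^{5/2}\lambda^{-n}a_n=\infty \qquad\text{for every } d\le 7,
\]
and that the mean-field upper bound on the susceptibility fails in these dimensions. This holds on every periodic graph, and no critical exponent is assumed to exist. Together with a theorem of Hara and Slade, it shows that the upper critical dimension of sufficiently spread-out bond animals is eight. The main step is that, in any dimension, the mean-field bound on the susceptibility forces long paths inside an animal to be at most diffusive.}
\end{center}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be a connected, locally finite graph with vertex set $V=\Z^d\times F$, where $F$ is finite, and suppose that $E$ is invariant under translations of the first coordinate. We call such a graph \emph{periodic}, and we call the first coordinate $\bar x\in\Z^d$ of a vertex $x$ its \emph{position}. The main examples are the nearest-neighbour lattice $\Z^d$ and the spread-out lattices, in which all points within a fixed distance are adjacent. A \emph{site animal} is a finite, non-empty, connected set of vertices. On $\Z^d$ these are the polyominoes and polycubes. A \emph{bond animal} is a finite, non-empty, connected set of edges. Equivalently, it is a site animal of the line graph of $G$, which is again periodic.

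For either model, let $a_n$ be the number of translation classes of animals with $n$ elements. Put $\lambda=\limsup_n a_n^{1/n}\in[1,\infty)$ and $z_c=1/\lambda$. On $\Z^d$ the limit exists, by the concatenation argument of \cite{Kl}. For $z<z_c$, the \emph{susceptibility} and the \emph{correlation length} are given by
\[
\chi(z)=\sum_{n\ge1}n^2a_nz^n,\qquad
\xi(z)^2=\frac1{\chi(z)}\sum_{A}z^{|A|}\sum_{x,y\in A}|\bar x-\bar y|^2,
\]
where $A$ runs over translation classes of animals. One expects that $\chi(z)=(z_c-z)^{-\gamma+o(1)}$ and $\xi(z)=(z_c-z)^{-\nu+o(1)}$, with exponents that depend only on $d$. The mean-field values, which are those of branching random walk, are $\gamma=1/2$ and $\nu=1/4$.

In every dimension, $\chi(z)\ge c(z_c-z)^{-1/2}$ near $z_c$ \cite{BFG,TH}. So the question is for which $d$ the matching bound
\begin{equation}\label{eq:MF}
\chi(z)\le C(z_c-z)^{-1/2}\qquad\text{for all } z\in(0,z_c)
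\end{equation}
holds. Lubensky and Isaacson \cite{LI} predicted in 1979 that the upper critical dimension is $8$. Hara and Slade \cite{HS} proved \eqref{eq:MF} for sufficiently spread-out bond animals in all dimensions $d>8$. The other half of the prediction says that \eqref{eq:MF} is false for $d<8$.

\paragraph*{Our results} We prove this other half.

\begin{theorem}\label{thm:main}
Let $d\le7$. For site animals and for bond animals on any periodic graph of dimension $d$,
\[
\limsup_{z\uparrow z_c}\,(z_c-z)^{1/2}\chi(z)=\infty .
\]
In particular, $\limsup_{n\to\infty} n^{5/2}\lambda^{-n}a_n=\infty$.
\end{theorem}

The case $d=8$, where logarithmic corrections are expected, is not covered by our proof.

Theorem \ref{thm:main} concerns the number of animals only and makes no assumption on their shape. This is where the difficulty lies. A volume argument shows that \eqref{eq:MF} requires animals of size $n$ to have diameter of order at least $n^{2/d}$. For $4\le d\le 7$ this does not give a contradiction, because the paths inside an animal might be superdiffusive. The next theorem excludes this possibility.

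\begin{theorem}\label{thm:nu}
Let $d\ge1$, and suppose that \eqref{eq:MF} holds for site animals or for bond animals on a periodic graph of dimension $d$. Then
\[
\xi(z)\le (z_c-z)^{-1/4-o(1)}\qquad\text{as } z\uparrow z_c .
\]
\end{theorem}

Both theorems follow from Proposition \ref{prop:rho}. We replace an animal by its minimal spanning tree, and we encode a tree with two marked vertices as a word whose letters are the branches along the path between them. Cut such a word into blocks of length $m$. We show that under \eqref{eq:MF}, at most scales $m$, only neighbouring blocks interact. The reason is that an interaction at scale $m$ can be prolonged to a pair of much longer words that \emph{first} interact at scale $m$, and these events are disjoint for well separated scales. At a scale where only neighbouring blocks interact, the words are described by a transfer operator with a spectral gap, so their displacement is either diffusive or ballistic. The second case is impossible, because the trees branch and a tripod cannot be straight between all three pairs of its ends.

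\paragraph*{Related work} The lower bound on $\chi$ and the square condition, a diagrammatic sufficient condition for \eqref{eq:MF}, go back to Bovier, Fr\"ohlich and Glaus \cite{BFG} and to Tasaki and Hara \cite{TH}. For mean-field behaviour of nearest-neighbour models in high dimensions, see \cite{HS,FH}. In low dimensions, Parisi and Sourlas \cite{PS} predicted $a_n\asymp n^{-1}\lambda^n$ for $d=2$ and $a_n\asymp n^{-3/2}\lambda^n$ for $d=3$. Brydges and Imbrie \cite{BI} proved the corresponding statements for a continuum model, through an exact identity that is not available for lattice animals. On $\Z^d$, Madras \cite{Ma} proved $a_n\le Cn^{-(d-1)/d}\lambda^n$, and lower bounds of the form $n^{-C\log n}\lambda^n$ go back to Janse van Rensburg \cite{JvR}.

For percolation, Chayes and Chayes \cite{CC} and Tasaki \cite{Ta} showed that the critical exponents cannot all take their mean-field values for $d<6$. B\"aumler and Berger \cite{BB} excluded mean-field behaviour for some long-range percolation models by comparing a lower bound that holds at criticality with an upper bound averaged over the location of a cut. The lower bound in Proposition \ref{prop:rho} is a comparison of this kind. For the Ising model, Duminil-Copin and Panis \cite{DP} proved that the bubble diagram diverges for $d=3,4$.

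Several of our tools are borrowed. The decomposition into a backbone and ribs is standard \cite{HS}. The bound on $Z_\ell$ in Lemma \ref{lem:Z} resembles an argument of Sapozhnikov \cite{Sa}, and the one-arm recursion in Lemma \ref{lem:point} is that of Kozma and Nachmias \cite{KN}. That a tripod cannot be straight is the principle behind the lower bounds for embedding trees in Hilbert space \cite{Bo,Mat}.

\section{Proofs}

By passing to the line graph, it suffices to treat site animals. We first turn them into trees. Order $V$ lexicographically, write every edge as an increasing pair, and order these pairs lexicographically. This total order on $E$ is translation invariant. Let $\cT$ be the set of finite subtrees $T$ of $G$ with the following property: every edge $xy$ of $G$ that joins two vertices of $T$ and does not belong to $T$ is larger than all edges on the path from $x$ to $y$ in $T$. Every site animal has exactly one spanning tree in $\cT$, namely its minimal spanning tree. The definition gives:
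\begin{itemize}
\item[(T1)] $\cT$ is closed under translations and under taking subtrees.
\item[(T2)] Let $T$ be a finite subtree of $G$. If any two vertices of $T$ that are adjacent in $G$ lie in a common subtree of $T$ that belongs to $\cT$, then $T\in\cT$.
\end{itemize}
From now on a \emph{tree} is an element of $\cT$. We write $|T|$ for its number of vertices, $d_T$ for its graph distance, and $w(T)=z_c^{|T|}$ for its \emph{weight}. The weight of a set is the sum of the weights of its elements. Trees with marked vertices are always counted up to translation. Thus $\chi(z)=\sum_{(T,x,y)}z^{|T|}$.

For three vertices $x_1,x_2,x_3$ of a tree $T$, the three paths between them have a unique common vertex $o$. We call it the \emph{centre}, and we call the numbers $d_T(o,x_i)$ the \emph{legs}. We can split $T$ into three subtrees $T_i\ni o,x_i$, any two of which meet only in $o$. The marked trees $(T_i,o,x_i)$ determine $(T,x_1,x_2,x_3)$, and their sizes add up to $|T|+2$. We refer to this as \emph{splitting at the centre}.

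This also gives the known lower bound on $\chi$. Indeed, $\chi_N(z)=\sum_{n\le N}n^2a_nz^n$ satisfies $z\chi_N'\le z^{-2}\chi_N^3$, so that $|(\chi_N^{-2})'|\le 2z^{-3}$. Integrating from $z$ to $z'>z_c$, and letting $N\to\infty$ and then $z'\downarrow z_c$, we get
\begin{equation}\label{eq:lower}
\chi(z)^{-2}\le 2z^{-3}(z_c-z).
\end{equation}

\emph{For the rest of the paper we assume \eqref{eq:MF}.} We use it in the equivalent form
\begin{equation}\label{eq:MFs}
\chi(z_ce^{-s})\le Cs^{-1/2}\qquad\text{for all } s>0 .
\end{equation}
The constants $c,C\in(0,\infty)$ may change from line to line. Unless stated otherwise, they depend only on $G$ and on the constant in \eqref{eq:MF}.

\subsection{Words and a priori bounds}

Fix $r\ge1$ such that the positions of adjacent vertices are at distance at most $r$. Two vertices $x,y$ are \emph{close} if $|\bar x-\bar y|\le r$. A \emph{step} is a vector $e\in\Z^d$ with $|e|\le r$, and $D$ is the number of steps. A \emph{letter} is a pair $(R,e)$, where $R$ is a rooted tree whose root has position $0$, and $e$ is a step.

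For a word $\omega=(R_1,e_1)\cdots(R_\ell,e_\ell)$ of length $\ell$, the $i$-th \emph{rib} is the translate of $R_i$ by $e_1+\dots+e_{i-1}$. The vertices and roots of $\omega$ are those of its ribs. We put
\[
X(\omega)=e_1+\dots+e_\ell,\qquad |\omega|=\sum_i|R_i|,\qquad w(\omega)=z_c^{|\omega|}.
\]
The weight is multiplicative under concatenation. A word is \emph{admissible} if its ribs are disjoint, consecutive roots are adjacent, and the ribs together with the edges between consecutive roots form an element of $\cT$. Let $\cW_\ell$ be the set of admissible words of length $\ell$, and let $Z_\ell=w(\cW_\ell)$, so that $Z_0=1$.

For $\ell\ge1$, an element of $\cW_\ell$ is the same as a marked tree $(T,x,y)$ with $d_T(x,y)=\ell-1$, together with an arbitrary last step. Here $x$ and $y$ are the first and the last root, which we call the \emph{ends}. We write $d_\omega$ for $d_T$. Since consecutive roots are always close, (T1) and (T2) give:
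\begin{itemize}
\item[(W1)] Admissibility is preserved by passing to a subword of consecutive letters, and by replacing ribs with subtrees that contain their roots.
\item[(W2)] A word is admissible if any two of its ribs that contain a close pair of vertices belong to a common admissible subword.
\end{itemize}
We often bound the weight of a set of words by cutting them into pieces and forgetting the constraints between the pieces. For example, $Z_{a+b}\le Z_aZ_b$.

\begin{lemma}\label{lem:Z}
There is $K<\infty$ such that $1\le Z_\ell\le K$ for all $\ell\ge0$. Moreover, for all real $N>0$ and all $\ell\ge1$,
\begin{gather}
\sum_{(T,o)}w(T)\min\{|T|,N\}\le C\sqrt N,\label{eq:trunc}\\
w(\omega\in\cW_\ell:|\omega|>N)\le \frac{C\ell}{\sqrt N},\qquad
w(\omega\in\cW_\ell:|\omega|\le N)\le \frac{C\sqrt N}{\ell}.\label{eq:size}
\end{gather}
In particular, the total weight $g$ of rooted trees is finite.
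\end{lemma}

\begin{proof}
We have $\min\{n,N\}\le 2N(1-e^{-n/N})$. So the left side of \eqref{eq:trunc} is at most $2N\int_0^{1/N}\chi(z_ce^{-s})\,ds$, and \eqref{eq:MFs} gives \eqref{eq:trunc}.

Let $Z_\ell(s)=\sum_{\omega\in\cW_\ell}z^{|\omega|}$ with $z=z_ce^{-s}$. Then $\sum_{\ell\ge1}Z_\ell(s)=D\chi(z)$. By \eqref{eq:lower} we have $\sum_\ell Z_\ell=\infty$. As $Z_1=Dg<\infty$, submultiplicativity forces $Z_\ell\ge1$ for all $\ell$.

For the upper bound, write $-Z_\ell'(s)=\sum_i\sum_\omega|R_i|z^{|\omega|}$ and replace the $i$-th rib by its root. This gives
\[
-Z_\ell'(s)\le \ell\, z^{-1}\chi(z)\,Z_\ell(s).
\]
By \eqref{eq:MFs}, it follows that $Z_\ell\le e^{C\ell\sqrt s}Z_\ell(s)$ for $s\le1$. Taking $s=\ell^{-2}$, we obtain $\sum_{a=0}^{\ell}Z_a\le C\ell$. Now average the inequality $\sqrt{Z_\ell}\le (Z_a+Z_{\ell-a})/2$ over $a\in\{0,\dots,\ell\}$ to get $Z_\ell\le K$.

Cutting out the $i$-th letter and using \eqref{eq:trunc}, we get $\sum_{\omega\in\cW_\ell}w(\omega)\min\{|R_i|,N\}\le C\sqrt N$. Summing over $i$ and applying Markov's inequality proves the first bound in \eqref{eq:size}. The second weight in \eqref{eq:size} is at most $K\,w(\omega\in\cW_a:|\omega|\le N)$ for each $a\in\{1,\dots,\ell\}$. The sum of these bounds over $a$ is at most $KD$ times the left side of \eqref{eq:trunc}.
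\end{proof}

Let $u(\ell)$ be the weight of the rooted trees that have a vertex at tree distance at least $\ell$ from the root. For $v\in\Z^d$, let $\tau_\ell(v)$ be the weight of the marked trees $(T,x,y)$ with $d_T(x,y)=\ell$ and $\bar y-\bar x=v$. Note that $\|\tau_\ell\|_1=Z_{\ell+1}/D\le K$.

\begin{lemma}\label{lem:point}
For all $\ell,m\ge1$ and $v\in\Z^d$,
\[
u(\ell)\le \frac C\ell\qquad\text{and}\qquad \sum_{a\ge m}\tau_a(v)\le \frac{C}{m^3}.
\]
\end{lemma}

\begin{proof}
In a tree counted by $u(2\ell)$, choose a path of length $2\ell$ from the root and cut its $\ell$-th edge. This produces a word in $\cW_\ell$ and a tree counted by $u(\ell)$, and these two determine the original tree. Treating trees with more than $N$ vertices separately, we get from \eqref{eq:trunc} and \eqref{eq:size} that
\[
u(2\ell)\le \frac{C}{\sqrt N}+\frac{C\sqrt N}{\ell}\,u(\ell).
\]
With $\sqrt N=\ell/(4C)$ this reads $2\ell\, u(2\ell)\le 8C^2+\frac12\ell\, u(\ell)$. The first claim follows by iteration and monotonicity.

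For the second claim we may assume $m\ge3$, since $\sum_a\tau_a(v)\le|F|g$. Put $k=\lfloor m/3\rfloor$. Take $(T,x,y)$ with $\bar x=0$, $\bar y=v$ and $d_T(x,y)\ge m$. For each $a\in\{k,\dots,2k\}$, split $T$ into two subtrees $T_1\ni x$ and $T_2\ni y$ that meet only in the vertex of the path from $x$ to $y$ at distance $a$ from $x$. Both $(T_1,x)$ and $(T_2,y)$ are counted by $u(k)$. As the positions of $x$ and $y$ are fixed, these two rooted trees determine their union $T$ and their common vertex, and hence also $a$. Therefore $(k+1)\sum_{a\ge m}\tau_a(v)\le z_c^{-1}u(k)^2$.
\end{proof}

\begin{lemma}\label{lem:density}
Let $x(\omega)$ denote the first end of $\omega$, or let it denote the last end. Let $n,m\ge1$ and $v\in\Z^d$.
\begin{itemize}
\item[(a)] The words $\omega\in\cW_n$ that have a vertex $y$ with $d_\omega(x,y)\ge m$ and $\bar y-\bar x=v$ have weight at most $Cm^{-2}$. If $y$ is required to be a root, their weight is at most $Cm^{-3}$.
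\item[(b)] $\sum_{\omega\in\cW_n}w(\omega)\,|\{y:d_\omega(x,y)<m\}|\le Cm^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Split at the centre of $x$, $y$ and the other end. Let $a$ and $b$ be the legs towards $x$ and $y$. The third leg is $n-1-a$, so the third piece contributes at most $K$. The sum in (b) is thus at most $C\sum_{a+b<m}K^3\le Cm^2$.

Likewise, the first weight in (a) is at most $C\sum_{a+b\ge m}\tau_a*\tau_b(v)$. By symmetry it suffices to sum over $a\ge b$. For $i\ge0$, the terms with $2^{i-1}m\le a<2^im$ contribute at most
\[
\Big\|\sum_{a\ge 2^{i-1}m}\tau_a\Big\|_\infty\ \sum_{b<2^im}\|\tau_b\|_1\le C(2^im)^{-2},
\]
and we sum this over $i$. If $y$ is a root, then $b=0$ and $a\ge m$, and Lemma \ref{lem:point} applies directly.
\end{proof}

\subsection{Prolonging a word}

For an admissible word $\pi$, define
\[
f_n^+(\pi)=w(\omega\in\cW_n:\pi\omega\text{ is admissible}),\qquad
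f_n^-(\pi)=w(\omega\in\cW_n:\omega\pi\text{ is admissible}),
\]
and put $h_n^\pm=\sup_{n'\ge n}f^\pm_{n'}$. The functions $h_n^\pm$ are non-increasing in $n$ and bounded by $K$. By (W1) and Lemma \ref{lem:Z},
\begin{equation}\label{eq:fh}
f_n^\pm\le h_n^\pm\le Kf_n^\pm .
\end{equation}
The next lemma says that a typical word can be prolonged as soon as a final segment of comparable length can be prolonged. It is important that $\delta'$ does not depend on $n$.

\begin{lemma}\label{lem:prune}
For all $L\ge1$ and $\eps,\delta>0$ there are $\delta'>0$ and $m_0$ such that the following holds for all $m\ge m_0$, all $a\in[m,Lm]$ and all $n\ge1$. Write $\pi\in\cW_a$ as $\pi=\pi'\eta$, where $\eta$ has length $m$. Then
\[
w\big(\pi\in\cW_a: f_n^+(\eta)\ge\delta,\ f_n^+(\pi)<\delta'\big)\le\eps .
\]
The same holds for $f_n^-$, with $\pi=\eta\pi'$.
\end{lemma}

\begin{proof}
We treat $f^+_n$. The other case is identical, as Lemma \ref{lem:density} applies to both ends. For $\omega\in\cW_n$, consider the concatenation $\pi\omega$, which need not be admissible. Let $Y(\pi,\omega)$ be the number of vertices of $\omega$ whose position is within distance $2r$ of that of a vertex of $\pi'$. Let $Y_0(\pi,\omega)$ be the number of roots among them. We claim that
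\begin{equation}\label{eq:contacts}
\sum_{\substack{\pi\in\cW_a,\ |\pi|\le N\\ \omega\in\cW_n}}w(\pi\omega)\,Y\le C\Big(\frac N{m^2}+1\Big),\qquad
\sum_{\substack{\pi\in\cW_a,\ |\pi|\le N\\ \omega\in\cW_n}}w(\pi\omega)\,Y_0\le C\Big(\frac N{m^3}+\frac1m\Big).
\end{equation}
First count the vertices of $\omega$ at tree distance at least $m$ from its first end. For fixed $\pi$, there are at most $CN$ relevant positions relative to that end. So Lemma \ref{lem:density}(a), applied to $\omega$, gives the terms $N/m^2$ and $N/m^3$.

Next fix $\omega$ and one of its remaining vertices. All vertices of $\pi'$ are at tree distance at least $m$ from the last end of $\pi$. By Lemma \ref{lem:density}(a), applied to $\pi$, the words $\pi$ for which our vertex is counted have weight at most $Cm^{-2}$. The weighted number of remaining vertices is at most $Cm^2$ by Lemma \ref{lem:density}(b), and in each $\omega$ at most $m$ of them are roots. This proves \eqref{eq:contacts}.

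Choose $N=Hm^2$, with $H=H(L,\eps)$ so large that the words with $|\pi|>N$ have weight at most $\eps/2$. This is possible by \eqref{eq:size}. By \eqref{eq:contacts} and Markov's inequality, there is $H'=H'(L,\eps)$ such that for large $m$, all $\pi$ outside a set of weight $\eps$ satisfy
\[
\sum_{\omega\in\cW_n}w(\omega)Y(\pi,\omega)\le H',\qquad \sum_{\omega\in\cW_n}w(\omega)Y_0(\pi,\omega)\le\delta/3 .
\]
Fix such a $\pi$ with $f_n^+(\eta)\ge\delta$, and put $M=3H'/\delta$. The words $\omega$ for which $\eta\omega$ is admissible, $Y\le M$ and $Y_0=0$ have weight at least $\delta/3$.

In each rib of such an $\omega$, delete the vertices that are close to a vertex of $\pi'$, and keep the component of the root. No root is deleted, since $Y_0=0$. Call the resulting word $\omega^*$. Both $\pi$ and $\eta\omega^*$ are admissible, and no vertex of $\omega^*$ is close to a vertex of $\pi'$. So $\pi\omega^*$ is admissible by (W2).

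We recover $\omega$ from $\omega^*$ by gluing a rooted tree, possibly a single vertex, onto each of the at most $M$ vertices counted by $Y(\pi,\omega^*)$. So the words $\omega$ that lead to a given $\omega^*$ have weight at most $(g/z_c)^Mw(\omega^*)$. Hence $f_n^+(\pi)\ge\delta':=(z_c/g)^M\delta/3$.
\end{proof}

\subsection{Interactions between distant blocks}

Cut a word of length $nm$ into $n$ \emph{blocks} of length $m$. We call it a \emph{chain} if every block and every pair of consecutive blocks is admissible. Let $\cC_{n,m}\supseteq\cW_{nm}$ be the set of chains, and put
\[
q_n(m)=w(\cC_{n,m}\setminus\cW_{nm}).
\]

\begin{proposition}\label{prop:chains}
For every $n\ge1$ and every $\eps>0$, the set $\{j\in\mathbb N:q_n(2^j)>\eps\}$ has density zero.
\end{proposition}

\begin{proof}
For $k\ge3$, let $\cM_{k,m}$ be the set of inadmissible words of $k$ blocks that become admissible when the first block is removed, and also when the last block is removed. Every inadmissible chain contains such a word, so $q_n(m)\le nK^n\sum_{k=3}^nw(\cM_{k,m})$. It therefore suffices to fix $k\ge3$ and $\eps>0$, to assume that
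\[
S=\{j:w(\cM_{k,2^j})\ge\eps\}
\]
has positive upper density, and to derive a contradiction. Below, $m=2^j$ and $j\in S$ is large.

\medskip\noindent\emph{Step 1: removing margins.}
Let $\theta=2^{-t}$ with an integer $t\ge2$. Write $\omega\in\cM_{k,m}$ as
\[
\omega=\mu^-\pi^-\pi^+\mu^+,
\]
where $\mu^-$ and $\mu^+$ have length $\theta m$, and $\mu^-\pi^-$ is the first block. By \eqref{eq:size}, the words with $|\mu^-|>\theta m^2$ have weight at most $C\sqrt\theta$. In the admissible word $\pi^+\mu^+$, all vertices of the last block are at tree distance at least $m$ from the first end. So by Lemma \ref{lem:density}(a), the words in which $|\mu^-|\le\theta m^2$ and some vertex of $\mu^-$ is close to a vertex of the last block have weight at most $C\theta$. The same bounds hold for $\mu^+$ and the first block. Fix $t$ such that all these words together have weight at most $\eps/4$, and discard them.

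For every remaining word, $\pi^-\pi^+$ is inadmissible. Otherwise, any two ribs containing a close pair would lie in one of three admissible subwords: $\pi^-\pi^+$, the first $k-1$ blocks, or the last $k-1$ blocks. Then $\omega$ would be admissible by (W2).

\medskip\noindent\emph{Step 2: choosing the scales.}
For $i,L\ge0$ define
\[
\Phi(i,L)=\sum_{\eta\in\cW_{2^i}}w(\eta)\big(h^+_{2^{i+L}}(\eta)+h^-_{2^{i+L}}(\eta)\big)\in[0,2K^2].
\]
This is non-increasing in $L$. By a diagonal argument, there is a sequence of integers $J\to\infty$ along which $|S\cap[1,J]|/J$ tends to some $\alpha>0$, and along which $\bar\Phi(L)=\lim J^{-1}\sum_{i\le J}\Phi(i,L)$ exists for every $L$. Put $\delta=\eps/(12K^3)$, and fix $L$ with $\bar\Phi(L)-\inf\bar\Phi\le\alpha\delta/2$. For $L'\ge L$, let
\[
S(L')=\{j\in S: j\ge t+L,\ \Phi(j-t-L,L)-\Phi(j-t-L,L')\le\delta\}.
\]
By Markov's inequality,
\begin{equation}\label{eq:dens}
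S(L')\text{ has upper density at least }\alpha/2\text{ for every }L'\ge L .
\end{equation}

\medskip\noindent\emph{Step 3: prolonging both halves.}
Let $j\in S(L')$. Put $i=j-t-L$ and $\ell=2^{i+L'}$, and note that $\theta m=2^{i+L}$. Let $\eta^+$ consist of the last $2^i$ letters of $\pi^+$, and let $\eta^-$ consist of the first $2^i$ letters of $\pi^-$. Since $\eta^+\mu^+$ is admissible, the words in $\cM_{k,m}$ with $h^+_\ell(\eta^+)<\delta$ have weight at most
\[
K^2\sum_{\eta\in\cW_{2^i}}w(\eta)f^+_{\theta m}(\eta)\one\{h_\ell^+(\eta)<\delta\}
\le K^2\sum_{\eta\in\cW_{2^i}}w(\eta)\big(h^+_{\theta m}(\eta)-h_\ell^+(\eta)+\delta\big).
\]
The analogous bound holds for $\eta^-$. The two bounds add up to at most $K^2(\delta+2K\delta)\le\eps/4$, and we discard these words as well. By \eqref{eq:fh}, the remaining words satisfy $f_\ell^\pm(\eta^\pm)\ge\delta/K$.

The lengths of $\pi^\pm$ lie between $2^i$ and $k2^{t+L}\cdot 2^i$. Apply Lemma \ref{lem:prune} to both of them, with exceptional weight $\eps/(8K^2)$. After discarding further words of weight at most $\eps/4$, we have $f_\ell^\pm(\pi^\pm)\ge\delta'$, where $\delta'>0$ depends neither on $j$ nor on $L'$.

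Words of weight at least $\eps/4$ remain. Forgetting their margins, we obtain a set of pairs $(\pi^-,\pi^+)$ of weight at least $\eps/(4K^2)$ with the following properties:
\begin{itemize}
\item $f_\ell^-(\pi^-)\ge\delta'$ and $f_\ell^+(\pi^+)\ge\delta'$;
\item $\pi^-\pi^+$ is inadmissible;
\item the last $m/2$ letters of $\pi^-$ followed by the first $m/2$ letters of $\pi^+$ form an admissible word, since they lie in the first two blocks.
\end{itemize}

\medskip\noindent\emph{Step 4: the first interaction.}
Let $W\ge1$ be an integer and take $L'=W+t+L+k$. Let $j_0$ be large and put $\ell_0=k2^{j_0+W}$. For $(\omega^-,\omega^+)\in\cW_{\ell_0}\times\cW_{\ell_0}$, let $\sigma$ be the least $s$ for which the last $s$ letters of $\omega^-$ followed by the first $s$ letters of $\omega^+$ form an inadmissible word. Put $\sigma=\infty$ if there is no such $s$.

Let $j\in S(L')\cap[j_0,j_0+W)$. Then $km\le\ell_0\le\ell$. For each pair from Step 3, prolong $\pi^-$ to the left and, separately, $\pi^+$ to the right, to admissible words of length $\ell_0$. By \eqref{eq:fh}, the possible prolongations have weight at least $\delta'/K$ on each side. Therefore
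\[
w\big((\omega^-,\omega^+):2^{j-1}<\sigma\le k2^j\big)\ge c_0:=\frac{\eps\,\delta'^2}{4K^4}.
\]
The total weight of all pairs is at most $K^2$, and each value of $\sigma$ lies in $(2^{j-1},k2^j]$ for at most $k+1$ values of $j$. So $S(L')$ has at most $(k+1)K^2/c_0$ elements in $[j_0,j_0+W)$, for every large $j_0$. As $c_0$ does not depend on $W$, this contradicts \eqref{eq:dens} when $W$ is large.
\end{proof}

\subsection{The displacement of a chain}

Define
\[
M_\ell=\sum_{\omega\in\cW_\ell}w(\omega)|X(\omega)|^2,\qquad \rho_m^2=\max_{\ell\le m}M_\ell .
\]
We have $\rho_m\ge\rho_1>0$, because the last step of a word is arbitrary. Cutting a word in two gives
\begin{equation}\label{eq:double}
M_{a+b}\le 2K(M_a+M_b),\qquad \rho_{2m}^2\le4K\rho_m^2 .
\end{equation}

\begin{proposition}\label{prop:diffusive}
Let $m$ run through a sequence of positive integers along which $q_n(m)\to0$ for every $n$, and let $\cU$ be a free ultrafilter on the index set of this sequence. Then there is $C_0<\infty$ such that
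\[
\lim_{\cU}\frac{\rho_{nm}^2}{\rho_m^2}\le C_0\,n\qquad\text{for all } n\ge1 .
\]
\end{proposition}

\begin{proof}
In this proof, constants may depend on the sequence and on $\cU$. The word \emph{eventually} means ``on a set of indices that belongs to $\cU$''.

\medskip\noindent\emph{Step 1: the transfer operator.}
On $\ell^\infty(\cW_m)$, define an operator and a functional by
\[
(A_m\psi)(\omega)=\sum_{\omega'\in\cW_m}w(\omega')\one\{\omega\omega'\text{ is admissible}\}\psi(\omega'),\qquad
\phi_m(\psi)=\sum_{\omega\in\cW_m}w(\omega)\psi(\omega).
\]
Both have norm at most $K$, and $\|A_m^n\|\le w(\cC_{n,m})\le K+q_n(m)$.

Consider the ultraproduct of the spaces $\ell^\infty(\cW_m)$, that is, the space of bounded sequences modulo those whose norms tend to $0$ along $\cU$. It is a Banach lattice. A bounded sequence of operators induces an operator on it, whose norm is the limit of the norms, and a uniform bound on the rank is preserved \cite{He}. Let $A$ and $\phi$ be induced by $A_m$ and $\phi_m$. Then $A$ is positive and $\|A^n\|\le K$ for all $n$.

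The operator $A^2$ is compact. Indeed, $A_m^2$ factors as
\[
\ell^\infty\hookrightarrow\ell^2(w)\xrightarrow{A_m}\ell^2(w)\xrightarrow{A_m}\ell^\infty .
\]
The outer maps have norm at most $\sqrt K$, and the middle one has Hilbert--Schmidt norm at most $K$. So for every $s$, the operator $A_m^2$ is within $K^2/\sqrt s$ of an operator of rank at most $s$, and the same is true of $A^2$.

We claim that there are an integer $p\ge1$, a projection $P$ and $\beta\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\|A^{pn}-P\|\le C\beta^n\qquad\text{for all } n\ge0 .
\end{equation}
This is a standard Perron--Frobenius argument. As $A^2$ is compact, the non-zero spectrum of $A$ consists of isolated eigenvalues of finite algebraic multiplicity \cite[Section VII.4]{DS}. As $A$ is power bounded, these have modulus at most $1$, and those of modulus $1$ are semisimple. Let $P$ be the spectral projection for the eigenvalues of modulus $1$. It has finite rank, and $\|A^n(I-P)\|$ decays exponentially.

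Choose $n_i\to\infty$ such that the $n_i$-th powers of all these eigenvalues tend to $1$. Then $A^{n_i}\to P$, so $P$ is positive. Its range is therefore a finite-dimensional Archimedean vector lattice in the induced order, and so it is order isomorphic to some $\mathbb R^s$ \cite{Sc}. On this range $A$ has the positive inverse $\lim_i A^{n_i-1}$, so it permutes the coordinate axes. Hence some power $A^p$ acts on it as a positive diagonal matrix with eigenvalues of modulus $1$, that is, as the identity. This proves \eqref{eq:gap}.

\medskip\noindent\emph{Step 2: second moments.}
Put $\bar m=pm$. Divide a chain in $\cC_{pn,m}$ into $n$ groups of $p$ blocks, and let $U_i$ be the displacement $X$ of the $i$-th group, divided by $\rho_m$. For a function $\Psi$ of the chain, write
\[
\langle\Psi\rangle_n=\lim_{\cU}\sum_{\omega\in\cC_{pn,m}}w(\omega)\Psi(\omega).
\]
We have $\langle1\rangle_n\le K$. Cutting out single blocks gives $\langle|U_i|^2\rangle_n\le p^2K^2$.

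Let $B$ be the $\mathbb R^d$-valued operator induced by
\[
(B_m\psi)(\omega)=\sum_{\omega_1,\dots,\omega_p\in\cW_m}w(\omega_1\cdots\omega_p)\,\one\{\omega\omega_1\cdots\omega_p\text{ is a chain}\}\,\frac{X(\omega_1\cdots\omega_p)}{\rho_m}\,\psi(\omega_p).
\]
Its coordinates have norm at most $pK^p$, by the Cauchy--Schwarz inequality. For $2\le i<j\le n$,
\[
\langle U_i\cdot U_j\rangle_n=\phi\big(A^{p(i-1)-1}B\cdot A^{p(j-i-1)}BA^{p(n-j)}1\big),
\]
where the dot stands for a sum over the $d$ coordinates. Put $\Theta=\phi(A^{p-1}PB\cdot PBP1)$. By \eqref{eq:gap},
\[
|\langle U_i\cdot U_j\rangle_n-\Theta|\le C(\beta^i+\beta^{j-i}+\beta^{n-j}).
\]
This also holds for $i=1$, since the left side is bounded. For $n=a+b$, let $S=U_1+\dots+U_a$ and $S'=U_{a+1}+\dots+U_n$. Summing the last bound, we get
\begin{equation}\label{eq:moments}
\langle|S|^2\rangle_n=a^2\Theta+O(a),\quad
\langle|S'|^2\rangle_n=b^2\Theta+O(b),\quad
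\langle S\cdot S'\rangle_n=ab\,\Theta+O(a+b).
\end{equation}
In particular $\Theta\ge0$, and for $a,b\ge1$,
\begin{equation}\label{eq:straight}
\Big\langle\Big|\frac Sa-\frac{S'}b\Big|^2\Big\rangle_{a+b}\le C\Big(\frac1a+\frac1b\Big).
\end{equation}

\medskip\noindent\emph{Step 3: paths have nearly constant velocity.}
For distinct vertices $x,y$ of a tree $T$, define
\[
v(x,y)=\frac{\bar m}{\rho_m}\cdot\frac{\bar y-\bar x}{d_T(x,y)} .
\]
We claim that for every fixed $H$, eventually, for all integers $s,t\in[\bar m,H\bar m]$,
\begin{equation}\label{eq:velocity}
\sum_{(T,x,y):\,d_T(x,y)=s+t}w(T)\,|v(x,o)-v(o,y)|^2\le C\Big(\frac{\bar m}s+\frac{\bar m}t\Big).
\end{equation}
Here $o$ is the vertex of the path from $x$ to $y$ at distance $s$ from $x$, and $C$ does not depend on $H$.

Write $s=a\bar m+s'$ and $t=b\bar m+t'$ with $0\le s',t'<\bar m$. Cut the word that corresponds to $(T,x,y)$, with last step $0$, into pieces of lengths $s'$, $(a+b)\bar m$, $t'$ and $1$. The second piece is a chain, and we compute $S$ and $S'$ from it. Let $\rho_mQ$ and $\rho_mQ'$ be the displacements of the first and third pieces. Then $v(x,o)=(Q+S)/(a+s'/\bar m)$, and similarly for $v(o,y)$. So
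\[
\Big|v(x,o)-\frac Sa\Big|\le\frac{|Q|}a+\frac{|S|}{a^2},\qquad
\Big|v(o,y)-\frac{S'}b\Big|\le\frac{|Q'|}b+\frac{|S'|}{b^2}.
\]
Now forget the constraints between the four pieces. The weighted sums of $|Q|^2$ and $|Q'|^2$ are bounded, by \eqref{eq:double}. Only finitely many pairs $(a,b)$ occur, so \eqref{eq:velocity} follows from \eqref{eq:moments} and \eqref{eq:straight}.

\medskip\noindent\emph{Step 4: $\Theta=0$.}
Suppose that $\Theta>0$, and take $a=b=n$ large. Then $\langle S\cdot S'\rangle_{2n}\ge\Theta n^2/2$. Cutting the chain in the middle gives $\langle|S|^2|S'|^2\rangle_{2n}\le Cn^4$. So for every $\kappa'>0$, the Cauchy--Schwarz inequality yields
\[
\Theta n^2/2\le C\kappa' n^2+Cn^2\big\langle\one\{|S|>\kappa' n\}\big\rangle_{2n}^{1/2}.
\]
For small $\kappa'$, the chains with $|S|>\kappa'n$ thus have weight bounded below, uniformly in large $n$. Keep only their first halves, discard those that are inadmissible, and forget the last step. The discarded weight tends to $0$, and the last step changes $S$ by at most $r/\rho_1$. We conclude that there is $\kappa>0$ such that for every large $n$, eventually, the marked trees $(T,x_1,x_2)$ with
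\begin{equation}\label{eq:fast}
d_T(x_1,x_2)=\ell:=n\bar m-1\qquad\text{and}\qquad|v(x_1,x_2)|\ge\kappa
\end{equation}
have weight at least $\kappa$.

By \eqref{eq:size}, those with $|T|\le c_1\ell^2$ have weight at most $C\sqrt{c_1}$. By Lemma \ref{lem:point}, those with a vertex at tree distance more than $L\ell$ from the path between $x_1$ and $x_2$ have weight at most $C(\ell+1)u(L\ell)\le C/L$. Fix $c_1>0$ and an integer $L$, both independent of $n$, such that these two weights add up to at most $\kappa/2$. In each of the other trees, choose a third vertex $x_3$ in all possible ways. We obtain a set of tuples $(T,x_1,x_2,x_3)$ of weight at least $c_2\ell^2$, where $c_2=c_1\kappa/2$. They satisfy \eqref{eq:fast}, and their legs satisfy $s_1+s_2=\ell$ and $s_3\le L\ell$.

Splitting at the centre $o$ shows that the tuples with given legs have weight at most $C$. So for fixed $\theta>0$ and large $n$, those with $\min_is_i<\theta\ell$ have weight at most $C\theta L\ell^2$. Fix $\theta$ such that this is at most $c_2\ell^2/3$.

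Now fix legs with $\min_is_i\ge\theta\ell$, and two indices $i\ne j$. Remove the component of $T-o$ that contains the third marked vertex. Summing over this component, together with the edge that joins it to $o$, costs a bounded factor. By \eqref{eq:velocity} with $H=Ln$ and Markov's inequality, the tuples with these legs and
\[
|v(o,x_i)+v(o,x_j)|>\kappa/2
\]
eventually have weight at most $C/(\kappa^2\theta n)$. There are at most $CL\ell^2$ choices for the legs and indices. So for large $n$, all these tuples together have weight at most $c_2\ell^2/3$.

Hence some tuple satisfies \eqref{eq:fast}, has three positive legs, and has $|v(o,x_i)+v(o,x_j)|\le\kappa/2$ for all three pairs $i\neq j$. The last three inequalities imply $|v(o,x_i)|\le3\kappa/4$ for each $i$. But $v(x_1,x_2)$ is a convex combination of $-v(o,x_1)$ and $v(o,x_2)$. This contradicts \eqref{eq:fast}, so $\Theta=0$.

\medskip
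By \eqref{eq:moments} with $b=0$, we now have $\lim_{\cU}M_{a\bar m}/\rho_m^2\le Ca$ for every $a$. Every $\ell\le nm$ is of the form $a\bar m+s'$ with $a\le n$ and $0\le s'<\bar m$. So the proposition follows from \eqref{eq:double}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main} and Theorem \ref{thm:nu}}

\begin{proposition}\label{prop:rho}
Suppose that \eqref{eq:MF} holds. Then
\[
c\,m^{8/d}\le\rho_m^2\le m^{1+o(1)}\qquad\text{as } m\to\infty .
\]
\end{proposition}

\begin{proof}
Let $m<\ell\le2m$. Since $Z_\ell\ge1$, Markov's inequality shows that the words in $\cW_\ell$ with $|X|\le\sqrt2\rho_{2m}$ have weight at least $1/2$. Summing over $\ell$ and using Lemma \ref{lem:point}, we get
\[
\frac m2\le D\sum_{|v|\le\sqrt2\rho_{2m}+r}\ \sum_{a\ge m}\tau_a(v)\le C\rho_{2m}^d\,m^{-3}.
\]
This is the lower bound.

For the upper bound, fix $\kappa>0$. We claim that there is an integer $J$ with the following property: if $q_n(m)\le1/J$ for all $n\le J$, then
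\begin{equation}\label{eq:step}
\rho^2_{2^im}\le2^{(1+\kappa)i}\rho_m^2\qquad\text{for some } i\in\{1,\dots,J\}.
\end{equation}
Otherwise there is a counterexample $m_J$ for every $J$. Proposition \ref{prop:diffusive}, applied to the sequence $(m_J)$, then gives $2^{(1+\kappa)i}\le C_02^i$ for all $i$, which is false.

Call $j$ \emph{good} if $q_n(2^j)\le1/J$ for all $n\le J$. By Proposition \ref{prop:chains}, the other values of $j$ have density zero. Start at $j=0$. From a good $j$, move to $j+i$, with $i$ given by \eqref{eq:step} for $m=2^j$. From any other $j$, move to $j+1$ and use \eqref{eq:double}. All moves have length at most $J$, and $\rho_m$ is non-decreasing. So $\log_2\rho^2_{2^j}\le(1+\kappa)j+o(j)$. As $\kappa>0$ was arbitrary, this is the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the first limit superior is finite, then \eqref{eq:MF} holds. Proposition \ref{prop:rho} then gives $8/d\le1$, so $d\ge8$. The second statement follows, because a bound $a_n\le Cn^{-5/2}\lambda^n$ would imply \eqref{eq:MF}.
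\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nu}]
Let $z=z_ce^{-s}$ with $s$ small, fix $\kappa>0$, and put $\ell_0=s^{-1/2-\kappa}$. We have
\[
\chi(z)\xi(z)^2=\sum_{\ell\ge1}\ \sum_{(T,x,y):\,d_T(x,y)=\ell}z^{|T|}\,|\bar x-\bar y|^2 .
\]
The inner sum is at most $C\rho_{\ell+1}^2$. By Proposition \ref{prop:rho}, the terms with $\ell\le\ell_0$ therefore contribute at most $\ell_0^{2+o(1)}$.

The inner sum is also at most $r^2\ell^2Z_{\ell+1}(s)$. Since $\sum_{a\ge1} Z_a(s)\le Cs^{-1/2}$, there is $a\le Cs^{-1/2}$ with $Z_a(s)\le1/2$. Submultiplicativity and Lemma \ref{lem:Z} give $Z_\ell(s)\le Ce^{-c\ell\sqrt s}$. So the contribution of the terms with $\ell>\ell_0$ tends to $0$ as $s\to0$.

Finally, $\chi(z)\ge cs^{-1/2}$ by \eqref{eq:lower}. Hence $\xi(z)^2\le s^{-1/2-2\kappa-o(1)}$, and $\kappa>0$ was arbitrary.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BB} J. B\"aumler and N. Berger. Isoperimetric lower bounds for critical exponents for long-range percolation. arXiv preprint (2022).

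\bibitem{Bo} J. Bourgain. The metrical interpretation of superreflexivity in Banach spaces. \emph{Israel Journal of Mathematics}, 56 (1986) 222--230.

\bibitem{BFG} A. Bovier, J. Fr\"ohlich, and U. Glaus. Branched polymers and dimensional reduction. In \emph{Critical Phenomena, Random Systems, Gauge Theories (Les Houches 1984)}, North-Holland (1986).

\bibitem{BI} D. C. Brydges and J. Z. Imbrie. Branched polymers and dimensional reduction. \emph{Annals of Mathematics}, 158 (2003) 1019--1039.

\bibitem{CC} J. T. Chayes and L. Chayes. On the upper critical dimension of Bernoulli percolation. \emph{Communications in Mathematical Physics}, 113 (1987) 27--48.

\bibitem{DP} H. Duminil-Copin and R. Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. arXiv:2404.05700 (2024).

\bibitem{DS} N. Dunford and J. T. Schwartz. \emph{Linear Operators, Part I}. Interscience (1958).

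\bibitem{FH} R. Fitzner and R. van der Hofstad. NoBLE for lattice trees and lattice animals. \emph{Journal of Statistical Physics}, 185 (2021).

\bibitem{HS} T. Hara and G. Slade. On the upper critical dimension of lattice trees and lattice animals. \emph{Journal of Statistical Physics}, 59 (1990) 1469--1510.

\bibitem{He} S. Heinrich. Ultraproducts in Banach space theory. \emph{Journal f\"ur die reine und angewandte Mathematik}, 313 (1980) 72--104.

\bibitem{JvR} E. J. Janse van Rensburg. On the number of trees in $\Z^d$. \emph{Journal of Physics A}, 25 (1992) 3523--3528.

\bibitem{Kl} D. A. Klarner. Cell growth problems. \emph{Canadian Journal of Mathematics}, 19 (1967) 851--863.

\bibitem{KN} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Inventiones Mathematicae}, 178 (2009) 635--654.

\bibitem{LI} T. C. Lubensky and J. Isaacson. Statistics of lattice animals and dilute branched polymers. \emph{Physical Review A}, 20 (1979) 2130--2146.

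\bibitem{Ma} N. Madras. A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons. \emph{Journal of Statistical Physics}, 78 (1995) 681--699.

\bibitem{Mat} J. Matou\v{s}ek. On embedding trees into uniformly convex Banach spaces. \emph{Israel Journal of Mathematics}, 114 (1999) 221--237.

\bibitem{PS} G. Parisi and N. Sourlas. Critical behavior of branched polymers and the Lee--Yang edge singularity. \emph{Physical Review Letters}, 46 (1981) 871--874.

\bibitem{Sa} A. Sapozhnikov. Upper bound on the expected size of the intrinsic ball. \emph{Electronic Communications in Probability}, 15 (2010) 297--298.

\bibitem{Sc} H. H. Schaefer. \emph{Banach Lattices and Positive Operators}. Springer (1974).

\bibitem{Ta} H. Tasaki. Hyperscaling inequalities for percolation. \emph{Communications in Mathematical Physics}, 113 (1987) 49--65.

\bibitem{TH} H. Tasaki and T. Hara. Critical behavior in a system of branched polymers. \emph{Progress of Theoretical Physics Supplement}, 92 (1987) 14--25.

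\end{thebibliography}
\end{document}
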